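# The inverse spectral problem for periodic self-adjoint differential operators of arbitrary order

Claude

*Autonomous unpublished manuscript*

**Abstract.** We characterize the Floquet determinants of periodic self-adjoint ordinary differential operators of any order, with coefficients of any size in a prescribed Sobolev class. For order two this is due to Marchenko and Ostrovskii. In particular, we determine exactly which functions are Lyapunov functions of operators $\partial^4+\partial p\partial+q$. We also give a bijection between operators and spectral data, with no genericity assumption, and prove that finite-gap operators are dense.

## 1. Introduction and results

Let $D=-i\,d/dx$ and $\mathbb T=\mathbb R/\mathbb Z$. Fix integers $n\ge2$ and $s\ge0$. Let $\mathcal L_n^s$ be the set of formally self-adjoint operators
$$L=D^n+\sum_{j=0}^{n-2}u_jD^j,\qquad u_j\in H^{s+j}(\mathbb T).$$
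We call $L$ *real* if it maps real functions to real functions; this forces $n$ to be even. Let $M(\lambda)$ be the map $y\mapsto y(\cdot+1)$ on solutions of $Ly=\lambda y$. The *Floquet determinant*
$$F_L(\lambda,\mu)=\det(\mu-M(\lambda))$$
encodes the whole band structure of $L$ on $\mathbb R$. The inverse problem asks which functions $F$ occur, and which operators have a given $F$.

### Previous results

For $n=2$, Marchenko and Ostrovskii [MO] answered the first question, and McKean and Trubowitz [MT] described the isospectral sets.

For $n\ge3$, Badanin and Korotyaev [BK1, BK2] and Papanicolaou [P2] developed the direct theory, which gives necessary conditions on $F$. On the inverse side the following is known.

- Operators whose spectral curve has finite genus are given by Krichever's construction [Kr1]. For reality conditions in finite genus see Dubrovin [Du].
- McKean [Mc] and Badanin and Korotyaev [BK3] treated a non-self-adjoint third-order operator with small coefficients.
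- Bondarenko [Bo] obtained non-perturbative third-order results for a different set of data, consisting of two auxiliary spectra. She uses Yurko's theory [Yu] for separated boundary conditions.
- Papanicolaou [P1] studied the inverse problem for the periodic Euler–Bernoulli equation.

Curves of infinite genus have been studied for first-order systems [Sch] and two-dimensional operators [Kr2, FKT]. To my knowledge, no characterization of the functions $F_L$ was known for any $n\ge3$.

### New results

Let $F(\lambda,\mu)$ be a monic polynomial of degree $n$ in $\mu$ whose coefficients are entire in $\lambda$. The letter $\omega$ always denotes an $n$-th root of unity. Consider the following conditions.

**(A)** The roots of $F(z^n,\cdot)$ can be labelled so that $\mu_\omega(z)=e^{i\omega z}(1+o(1))$ as $|z|\to\infty$. The labelling need not be continuous.

**(R)** If $F(\lambda,\mu)=0$ and $|\mu|=1$, then $\lambda\in\mathbb R$.

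For $z\ne0$, the free multiplier $e^{iz}$ meets another free multiplier exactly at the points of
$$\mathcal A=\{a=2\pi m/(1-\omega):\ m\in\mathbb Z\setminus\{0\},\ \omega\ne1\}.$$
Under (A), for large $a\in\mathcal A$ the two roots near $e^{ia}$ collide at exactly two points $z=\alpha_a,\beta_a$ near $a$, counted with multiplicity (Lemma 5). We call $\gamma_a=\alpha_a^n-\beta_a^n$ the *gap* at $a$. Sums over $a$ run over all sufficiently large $a\in\mathcal A$.

**(G)** $\sum_a|a|^{2s}|\gamma_a|^2<\infty$.

**(S)** $F$ is real on $\mathbb R^2$, and its discriminant with respect to $\mu$ has only finitely many non-real zeros.

**Theorem 1.** *We have $F=F_L$ for some $L\in\mathcal L_n^s$ if and only if (A), (R) and (G) hold. For even $n$, the operator $L$ can be chosen real if and only if (S) also holds.*

For $H=\partial^4+\partial p\partial+q$ with real $p,q$, one has
$$F_H=(\mu^2-2\Delta_1\mu+1)(\mu^2-2\Delta_2\mu+1),$$
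where $\Delta_{1,2}=T_1\pm\sqrt\rho$ is the *Lyapunov function* [BK1]. The zeros of $\rho$ are called *resonances*.

**Corollary 2.** *Let $T_1,\rho$ be real entire functions. Then $T_1\pm\sqrt\rho$ is the Lyapunov function of some $H$ with real $p\in H^{s+2}(\mathbb T)$ and $q\in H^s(\mathbb T)$ if and only if the following hold.*

1. *With a suitable labelling, $\Delta_1(z^4)=\cosh z+o(e^{|\operatorname{Re}z|})$ and $\Delta_2(z^4)=\cos z+o(e^{|\operatorname{Im}z|})$ as $|z|\to\infty$.*
2. *If $\Delta_1(\lambda)$ or $\Delta_2(\lambda)$ lies in $[-1,1]$, then $\lambda$ is real.*
3. *All but finitely many zeros of $\rho$ are real.*
4. *$\sum_m m^{2s}\big(|\lambda_m^+-\lambda_m^-|^2+|r_m^+-r_m^-|^2\big)<\infty$.*

*Here, for large $m$, $\lambda_m^\pm=(\pi m+o(1))^4$ are the two zeros of $(T_1-(-1)^m)^2-\rho$, and $r_m^\pm=-4(\pi m+o(1))^4$ the two zeros of $\rho$, that condition 1 provides.*

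To each $L$ we also attach the pole divisor $\mathcal S_L$ of its normalized Floquet solution. The curve $F_L=0$ may be singular, so $\mathcal S_L$ is a generalized divisor. *Admissible* divisors are defined in §2.3 in terms of $F$ alone.

**Theorem 3.** *The map $L\mapsto(F_L,\mathcal S_L)$ is a bijection from $\mathcal L_n^s$ onto the set of pairs $(F,\mathcal S)$ such that $F$ satisfies (A), (R), (G) and $\mathcal S$ is admissible. For even $n$, $L$ is real if and only if $F$ is real on $\mathbb R^2$ and $\mathcal S$ is invariant under complex conjugation.*

The proof recovers $L$ from a uniquely solvable linear Fredholm equation.

**Theorem 4.** *The finite-gap operators, meaning those with $\gamma_a=0$ for all large $a$, are dense in $\mathcal L_n^s$. The same holds within the real operators.*

Unlike [MO] for $n=2$, we do not give free parameters for the functions satisfying (R).

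**Method.** Condition (A) makes the curve a plane with a compact core and small handles. Condition (R) makes the set $|\mu|=1$ divide it into two mirror halves. Cauchy's theorem on one half then gives a vanishing lemma, which takes the place of a smallness assumption.

This positivity mechanism is classical in finite genus [Du] and underlies the Helton–Vinnikov theorem [HV]. We also use Krichever's Baker–Akhiezer argument [Kr1], the boundary-value viewpoint of Segal and Wilson [SW], generalized divisors [Ha, KLSS], and the Lyapunov–Schmidt method developed for Hill operators in [KM, DM, Pö].

Throughout, $\sigma=s+n-1\ge1$.

## 2. The spectral curve

### 2.1. Geometry at infinity

If $\omega=e^{2\pi ij/n}$, then $a=\pi m(1+i\cot(\pi j/n))$. Thus $a$ determines $m=m_a$ and $\omega=\omega_a$. The set $\mathcal A$ is uniformly separated and is invariant under $a\mapsto\bar a$ and $a\mapsto -a$. Put
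$$a':=\omega_aa=a-2\pi m_a=-\bar a.$$
For $\omega\neq1$ and $l\in\mathbb Z$,
$$|z-2\pi l-\omega z|=|1-\omega|\,\big|z-2\pi l/(1-\omega)\big|.\tag{1}$$
We can therefore fix $0<\delta<1/(100n)$ such that the points of $\mathcal A$ are at least $100\delta$ apart and
$$|a+2\pi l-\omega a|\ge100\delta\quad\text{unless }(l,\omega)=(0,1)\text{ or }(-m_a,\omega_a).\tag{2}$$
Call $r$ *good* if $\big||a|-r\big|>5\delta$ for all $a\in\mathcal A$. The numbers $|a|$ lie in $n-1$ arithmetic progressions of step at least $\pi$, so there are arbitrarily large good $r$.

**Lemma 5.** *Assume (A).*

*(i) For large $z$ with $\operatorname{dist}(z,\mathcal A)>\delta$, the polynomial $F(z^n,\cdot)$ has exactly one root $e^{ik(z)}$ with $k(z)=z+o(1)$. This root is simple and $k$ is holomorphic.*

*(ii) For large $a$, in $\mathbb B_a=\{|z-a|<5\delta,\ |k-a|<10\delta\}$ the curve $F(z^n,e^{ik})=0$ is given by*
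$$k=h_a(z)+g_a(z)w,\qquad w^2=(z-\alpha_a)(z-\beta_a).\tag{3}$$
*Here $\alpha_a,\beta_a=a+o(1)$, and $h_a,g_a$ are holomorphic, with*
$$h_a=a+\tfrac{1+\omega_a}2(z-a)+o(1),\qquad g_a=\tfrac{1-\omega_a}2+o(1).$$

*Proof.* In (i), the ratios $e^{i\omega z}/e^{iz}$ with $\omega\ne1$ stay away from $1$ by (1).

In (ii), by (2) there are exactly two roots $e^{ik_1},e^{ik_2}$ with $|k_j-a|<10\delta$, and $\{k_1,k_2\}=\{z,\ \omega_az+2\pi m_a\}+o(1)$. The functions $h_a=(k_1+k_2)/2$ and
$$d_a=(k_1-k_2)^2=(1-\omega_a)^2(z-a)^2+o(1)$$
are holomorphic. By Rouché's theorem $d_a$ has two zeros. Write $d_a=4g_a^2(z-\alpha_a)(z-\beta_a)$ and apply the maximum principle to $g_a^2-(1-\omega_a)^2/4$. ∎

Let $\Gamma=\{F=0\}$ and let $X$ be its normalization. The product of the roots is entire and tends to $1$, so $\mu\ne0$ on $\Gamma$. Hence $dk=d\mu/(i\mu)$ is a holomorphic differential on $X$.

For a large good $R$ put
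$$\Omega=\{z:\ |z|>R,\ \operatorname{dist}(z,\mathcal A)>2\delta\}.$$
We embed $\Omega$ in $\Gamma$ by $z\mapsto(z^n,e^{ik(z)})$. Then $dk/dz\to1$ at infinity in $\Omega$.

The *handle* $\Gamma_a=\Gamma_{a'}$ is the part of the curve (3) over $|z-a|<4\delta$. It is smooth if $\gamma_a\ne0$, and has one node otherwise. Over the annulus
$$\mathcal C_a=\{2\delta<|z-a|<4\delta\},$$
its sheet $w\approx z-a$ is the point $z\in\Omega$, and its other sheet is the point $\omega_az\in\Omega$.

Counting roots shows that $\Gamma$ is covered by $\Omega$, the handles with $|a|>R$, and the compact *core* $\{|\lambda|\le R^n\}$. The preimage of the circle $|\lambda|=R^n$ is the single circle $|z|=R$, so $X$ is connected.

### 2.2. Real structures

Put $X_+=\{|\mu|<1\}$ and $X_0=\{|\mu|=1\}$.

**Lemma 6.** *Assume (A) and (R). Then $(\lambda,\mu)\mapsto(\bar\lambda,1/\bar\mu)$ defines an antiholomorphic involution $\tau$ of $\Gamma$ and of $X$. It equals $z\mapsto\bar z$ on $\Omega$ and maps $\Gamma_a$ to $\Gamma_{\bar a}$. Its fixed set in $X$ is $X_0$. This set is a smooth curve, and $dk>0$ on it when it is oriented as $\partial X_+$.*

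*Proof.* Since $\operatorname{Im}k$ changes sign in $\Omega$, the set $X_0$ contains an arc. By (R), the holomorphic function $\overline{F(\bar\lambda,1/\bar\mu)}$ vanishes on that arc, hence on $X$. This defines $\tau$, and Lemma 5 gives its form at infinity.

Every fixed point lies in $X_0$. By (R), $\tau$ fixes the points of $X_0$ over smooth points of $\Gamma$. These are dense in $X_0$, because the zero set of a harmonic function has no isolated points. So $X_0$ is the fixed set of an antiholomorphic involution, and is therefore smooth.

At a zero of $dk$ the level set $\operatorname{Im}k=0$ would not be smooth. Hence $dk\ne0$ on $X_0$. Its sign follows from $X_+=\{\operatorname{Im}k>0\}$. ∎

We write $f^\#=\overline{f\circ\tau}$.

If $n$ is even and $F$ is real on $\mathbb R^2$, there is a second involution $\iota(\lambda,\mu)=(\bar\lambda,\bar\mu)$. It commutes with $\tau$, preserves $X_+$, and equals $z\mapsto-\bar z$ on $\Omega$. On $\mathbb B_a$ it is
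$$\iota(z,k)=(-\bar\omega_a\bar z,\ 2\pi m_a-\bar k),$$
with fixed set $\{z\in\mathbb Ra,\ \operatorname{Re}k=\pi m_a\}$.

For $z$ near $a$, the number $z^n$ is real exactly when $z\in\mathbb Ra$. On this diameter $\iota$ permutes $k_1,k_2$. Hence $d_a$ is real there, and
$$d_a(z)\le0\iff\text{a point of }\Gamma_a\text{ over }z\text{ is fixed by }\iota\iff\text{both are}.\tag{4}$$
Near the ends of the diameter $d_a>0$, because $(1-\omega_a)a$ is real.

### 2.3. Admissible divisors

For $\zeta\in\Gamma$, let $\mathcal O_\zeta$ be the local ring of $\Gamma$. Let $\mathcal K_\zeta$ be the ring of meromorphic germs on $X$ at the finite set of points above $\zeta$. Recall that $\mathcal O_\zeta$ contains every germ that vanishes to sufficiently high order at those points.

A *generalized divisor* $\mathcal S$ is a family of finitely generated $\mathcal O_\zeta$-modules
$$\mathcal O_\zeta\subset\mathcal S_\zeta\subset\mathcal K_\zeta,$$
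with $\mathcal S_\zeta=\mathcal O_\zeta$ outside a closed discrete set. A *section* of $\mathcal S$ is a meromorphic function whose germs lie in $\mathcal S$. At a smooth point this is simply a bound on the order of a pole.

For a point $\zeta_0$ with ideal $\mathfrak m$, put $\mathcal O(\zeta_0)=\{f:\mathfrak mf\subset\mathcal O\}$.

**Definition 7.** Assume (A), (R), (G). A generalized divisor $\mathcal S$ is *admissible* if there is a meromorphic differential $\eta$ on $X$, with $\eta/dz\to1$ at infinity in $\Omega$, such that the following hold.

- **(D1) Duality.** For each $\zeta$, the annihilator of $\mathcal S_\zeta$ under the pairing $(f,h)\mapsto\sum_{P\mapsto\zeta}\operatorname{Res}_P(fh\eta)$ on $\mathcal K_\zeta$ is $(\mathcal S_{\tau\zeta})^\#$.
- **(D2) Positivity.** For every local section $f$, the function $ff^\#\eta/dk$ is finite and nonnegative on $X_0$.
- **(D3) Tail.** For large $a$, $\mathcal S=\mathcal O(\zeta_a)$ on $\Gamma_a$ for some point $\zeta_a\in\Gamma_a$, and $\sum_a|a|^{2s}|\lambda(\zeta_a)-\alpha_a^n|^2<\infty$.

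If $\Gamma$ is smooth, then $\mathcal S$ is an ordinary effective divisor $\mathcal D$. Conditions (D1) and (D2) then say that $(\eta)=\mathcal D+\tau\mathcal D$ and $\eta\ge0$ on $X_0$. In all cases (D1) forces $\mathcal S=\mathcal O$ on $\Omega$ once $R$ is large.

Let $\zeta_a=(z_a,w_a)$ in the coordinates (3). The sections of $\mathcal O(\zeta_a)$ over $\Gamma_a$ are exactly the functions
$$f_1(z)+f_2(z)v,\qquad v=\frac{w+w_a}{z-z_a},\tag{5}$$
with $f_1,f_2$ holomorphic in the disc.

To see this, note that the sections of $\mathcal O$ are the functions $f_1+f_2w$, and that $\mathfrak m=(z-z_a,\,w-w_a)$. Thus $\mathfrak mv\subset\mathcal O$. Conversely, $(z-z_a)f\in\mathcal O$ gives $f=f_1+f_2v+c/(z-z_a)$, and then $(w-w_a)f\in\mathcal O$ forces $c=0$. In particular, $\mathcal O(\zeta_a)/\mathcal O$ is one-dimensional.

## 3. The direct problem

Let $L\in\mathcal L_n^s$. Condition (R) holds because the boundary condition $y(x+1)=\mu y(x)$ is self-adjoint for $|\mu|=1$.

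By Birkhoff's theorem [Na, §4], for large $z$ the equation $Ly=z^ny$ has a fundamental system with
$$D^jy_\omega=(\omega z)^je^{i\omega zx}(1+O(1/z)),\qquad 0\le j<n,\quad 0\le x\le1.$$
Hence $M(z^n)$ is similar to $(I+O(1/z))\operatorname{diag}(e^{i\omega z})$. Apply Gershgorin's theorem to the columns, as in [P2]. Each connected union of discs contains as many eigenvalues as discs, which gives (A).

### 3.1. Reduction to one or two Fourier modes

Write $y=e^{ikx}\sum_lc_le^{2\pi ilx}$. The equation $Ly=z^ny$ becomes
$$t_lc_l+\sum_{l'}V_{ll'}c_{l'}=0,$$
where
$$t_l=(k+2\pi l)^n-z^n,\qquad V_{ll'}(k)=\sum_j\hat u_j(l-l')(k+2\pi l')^j.$$
We consider two cases, with $z$ large:

- $z\in\Omega$, $k=k(z)$ and $I=\{0\}$;
- $(z,k)\in\mathbb B_a$ and $I=\{0,-m\}$, where $m=m_a$.

**Lemma 8.** *There are an $I\times I$ matrix $N=\operatorname{diag}(t_l)+O(|z|^{n-2})$ and functions $y_l(x)=e^{i(k+2\pi l)x}(1+o(1))$, $l\in I$, all holomorphic in the parameters, with the following property. The solutions with multiplier $e^{ik}$ are exactly the functions $y=\sum_{l\in I}c_ly_l$ with $(c_l)_{l\in I}\in\ker N$, and these $c_l$ are the Fourier coefficients above.*

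*In the second case, for $l\ne l'$ in $I$,*
$$N_{ll'}=V_{ll'}+O(|m|^{-s-1}\log|m|),\tag{6}$$
*and all estimates are uniform for $L$ in bounded sets.*

*Proof.* Put $\nu_l=|z|+|l|$, so that $|V_{ll'}|\le C\nu_{l'}^{n-2}$. For $l\notin I$, every factor of $t_l=\prod_\omega(k+2\pi l-\omega z)$ is bounded away from zero, by (1) or (2). All factors but the smallest have modulus at least $c\nu_l$. Hence
$$\sum_{l\notin I}\frac{\nu_l^{n-2}}{|t_l|}\le C\sum_\omega\sum_l\frac1{\nu_l(1+|k+2\pi l-\omega z|)}\le C\frac{\log|z|}{|z|}.\tag{7}$$
So the equations with $l\notin I$ are solved uniquely by a Neumann series in the norm $\sum\nu_l^{n-2}|c_l|$. This norm is finite for every Floquet solution. We obtain the functions $y_l$, and
$$N_{ll'}=t_l\delta_{ll'}+V_{ll'}+\sum_{r\ge1}(-1)^r\sum_{l_1,\dots,l_r\notin I}V_{ll_1}t_{l_1}^{-1}V_{l_1l_2}\cdots t_{l_r}^{-1}V_{l_rl'}.\tag{8}$$

If $|l-l'|=|m|$, one of the $r+1$ steps in each term has length at least $|m|/(r+1)$. Since $|\hat u_j(d)|\le C|d|^{-s-j}$, the bound on $V$ for that step improves by the factor $C(r+1)^{s+n}|m|^{-s-n+2}$. By (7), the $r$-th sum is at most
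$$C(r+1)^{s+n+1}|m|^{-s}\big(C\log|m|/|m|\big)^r.$$
Summing over $r\ge1$ gives (6). ∎

### 3.2. Conditions (G) and (S)

In the second case, divide the two rows of $N$ by $na^{n-1}$ and $n(a')^{n-1}$. The result is a matrix $\begin{pmatrix}A&B\\B'&A'\end{pmatrix}$ with
$$A=k-z+O(1/|a|),\qquad A'=k-2\pi m-\omega_az+O(1/|a|).$$
Let $e_a=\sup_{\mathbb B_a}(|B|+|B'|)$. By (6),
$$|a|^\sigma e_a\le C\sum_j|m|^{s+j}\big(|\hat u_j(m)|+|\hat u_j(-m)|\big)+C\frac{\log|m|}{|m|}.$$
Therefore
$$\sum_a|a|^{2\sigma}e_a^2<\infty.\tag{9}$$

By Cauchy's estimates, $(A,A')$ is a uniformly bi-Lipschitz coordinate system on a slightly smaller bidisc. It has a unique zero $(z^*,k^*)=(a,a)+O(1/|a|)$.

By Rouché's theorem, $\det N(z,\cdot)$ has exactly two zeros, which must be $k_1,k_2$. At $z=\alpha_a$ or $z=\beta_a$ the zero is double. There
$$AA'=O(e_a^2),\qquad A'\,\partial_kA+A\,\partial_kA'=O(e_a^2).$$
Since $\partial_kA$ and $\partial_kA'$ are $1+o(1)$, it follows that $A,A'=O(e_a)$ there. Hence
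$$|\alpha_a-z^*|+|\beta_a-z^*|\le Ce_a.\tag{10}$$
As $|\gamma_a|\asymp|a|^{n-1}|\alpha_a-\beta_a|$, this proves (G).

Now let $L$ be real. Then $F_L$ is real on $\mathbb R^2$, and $\overline{V_{ll'}(k)}=V_{-m-l,-m-l'}(2\pi m-\bar k)$. By (8),
$$\overline{N_{ll'}}=N_{-m-l,-m-l'}\circ\iota.\tag{11}$$
So $\iota$ fixes $(z^*,k^*)$, and on the fixed set of $\iota$ we have $\det N=|N_{00}|^2-|N_{0,-m}|^2$.

This real function is nonpositive at $(z^*,k^*)$ and positive at $(z^*,k^*+i\delta)$. Hence $\Gamma_a$ has an $\iota$-fixed point over $z^*$, and $d_a(z^*)\le0$ by (4). Since $d_a$ is positive at both ends of the diameter, both its zeros lie on the diameter. By Lemma 5, every large zero of the discriminant is some $\alpha_a^n$ or $\beta_a^n$. This proves (S).

### 3.3. The divisor of $L$

For $P\in X$, let $\psi_L(x,P)$ be the Floquet solution normalized by $\psi_L(0,P)=1$. By Lemma 8 this normalization is possible on $\Omega$, where
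$$\psi_L(x,z)=e^{ixz}(1+o(1))\quad\text{uniformly for }0\le x\le2.\tag{12}$$
By Cramer's rule, $\psi=\psi_L$ is meromorphic on $X$.

Define $\mathcal S_L$ to be the $\mathcal O$-module generated by the functions
$$\theta_j=D^j\psi(0,\cdot),\qquad 0\le j<n.$$
We have $\psi(x)=\sum_j\theta_j\varphi_j(x,\lambda)$, where the fundamental solutions $\varphi_j$ are entire in $\lambda$. For each $\lambda$ there are points $x_i$ with $\det\varphi_j(x_i,\lambda)\ne0$. So the functions $\psi(x,\cdot)$ also generate $\mathcal S_L$.

**Proposition 9.** *$\mathcal S_L$ is admissible, with $\eta=dk\big/\int_0^1\psi\psi^\#dx$.*

*Proof.* By (12), $\eta/dz\to1$. On $X_0$ we have $ff^\#\eta/dk=|f|^2/\int_0^1|\psi|^2dx$. The Cauchy data of a solution are bounded by its $L^2$ norm, locally uniformly in $\lambda$. This gives (D2).

*Proof of (D1).* Lagrange's identity reads
$$\bar y_2Ly_1-y_1\overline{Ly_2}=D\sum_{i,j<n}\Lambda_{ij}(x)\,D^iy_1\,\overline{D^jy_2},$$
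with $\Lambda$ periodic and invertible. Put $[P,Q]=\sum\Lambda_{ij}(0)\theta_i(P)\theta_j^\#(Q)$. Integrating over a period gives
$$(\lambda(P)-\lambda(Q))\int_0^1\psi(x,P)\psi^\#(x,Q)\,dx=-i\Big(\frac{\mu(P)}{\mu(Q)}-1\Big)[P,Q].$$
So $[P,Q]=0$ for distinct points over the same generic $\lambda$. Letting $Q\to P$ gives $[P,P]=d\lambda/\eta$.

Let $\operatorname{Tr}$ denote the sum over the $n$ points above $\lambda$. Inverting the matrix identity just obtained gives
$$\operatorname{Tr}\big(\theta_i^\#\theta_j\,\eta/d\lambda\big)=(\Lambda(0)^{-1})_{ij}.\tag{13}$$
Fix $\lambda_0$. Since $\mu\theta=M(\lambda)\theta$, the direct sum of the stalks of $\mathcal S_L$ over $\lambda_0$ is spanned by the $\theta_j$ over holomorphic germs in $\lambda$. A germ $h$ annihilates this sum exactly when all the traces $\operatorname{Tr}(h\theta_j\eta/d\lambda)$ are holomorphic at $\lambda_0$.

Write $h=\sum h_i(\lambda)\theta_i^\#$ with meromorphic $h_i$. By (13), the condition says that all $h_i$ are holomorphic. This is (D1).

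*Proof of (D3).* On $\Gamma_a$ write $\psi=c_0y_0+c_{-m}y_{-m}$. The functions $c_l=\int_0^1e^{-i(k+2\pi l)x}\psi\,dx$ are sections of $\mathcal S_L$, and they generate it. Put $\ell=y_0(0)$ and $\ell'=y_{-m}(0)$. Both are $1+o(1)$, and $\ell c_0+\ell'c_{-m}=1$. Hence $\mathcal S_L=\mathcal O+\mathcal Oc_0$.

Eliminating $c_{-m}$ from $Nc=0$ gives
$$(A-B\ell/\ell')\,c_0\in\mathcal O,\qquad(A'-B'\ell'/\ell)\,c_0\in\mathcal O.$$
The two brackets again form a coordinate system. Their common zero $\zeta_a$ lies within $Ce_a$ of $(z^*,k^*)$. It lies on $\Gamma_a$, because $AA'=BB'$ there. Thus $\mathcal O\subset\mathcal S_L\subset\mathcal O(\zeta_a)$ on $\Gamma_a$.

By (12), $c_0$ is $1+o(1)$ on one sheet over $\mathcal C_a$ and $o(1)$ on the other. If $c_0=f_1+f_2w$ with $f_1,f_2$ holomorphic in the disc, then $2f_2=(1+o(1))/(z-a)$ on $|z-a|=3\delta$. This contradicts Cauchy's theorem. Hence $\mathcal S_L\ne\mathcal O$, and so $\mathcal S_L=\mathcal O(\zeta_a)$. The summability follows from (9) and (10). ∎

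## 4. Reconstruction: proof of Theorem 3

Let $F$ satisfy (A), (R), (G), and let $\mathcal S$ be admissible. Put
$$\epsilon_a=|\alpha_a-\beta_a|+|z_a-\alpha_a|.$$
By (G) and (D3),
$$\sum_a|a|^{2\sigma}\epsilon_a^2<\infty,\qquad\text{and hence}\qquad\sum_a|a|^{\sigma-1}\epsilon_a<\infty.\tag{14}$$

### 4.1. When does a function on $\Omega$ extend to a section?

Let $\Pi_a$ denote the principal part of the Laurent series on $\mathcal C_a$. Let $\Pi_0$ denote the principal part on $\mathcal C_0=\{R<|z|<R+\delta\}$. Cauchy's formula gives
$$|\Pi_af(z)|\le\frac{C\sup_{\mathcal C_a}|f|}{|z-a|}\qquad\text{for }|z-a|>2\delta.\tag{15}$$

**Lemma 10 (handles).** *There are holomorphic functions $b_a$ on $\mathcal C_a$, with $|b_a|\le C\epsilon_a$, such that a holomorphic $f$ on $\Omega$ extends to a section over $\Gamma_a$ if and only if*
$$\Pi_a\big[f(z)-b_a(z)\big(f(z)-f(\omega_az)\big)\big]=0\tag{16}$$
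*holds for both $a$ and $a'$.*

*Proof.* On the two sheets over $\mathcal C_a$, the function $v$ in (5) takes values $v_\pm=\pm1+O(\epsilon_a)$. Solve the equations
$$f(z)=f_1+f_2v_+,\qquad f(\omega_az)=f_1+f_2v_-.$$
Then $f$ extends exactly when $f_1+f_2$ and $f_1-f_2$ extend holomorphically to the disc. The function $f_1+f_2$ is the bracket in (16), with $b_a=(v_+-1)/(v_+-v_-)$. Passing from $a$ to $a'$ exchanges the sheets and replaces $v$ by $-v$. So the condition on $f_1-f_2$ is (16) for $a'$. ∎

Let $U=\{P\in X:|\lambda|<(R+\delta)^n\}$. Glue the disc $\{R-\delta<|z|\le\infty\}$ to $U$. This gives a compact Riemann surface $\hat X$, of genus $g$ say.

Let $H_+$ be the space of holomorphic functions on $|z|<R+\delta$. Let $H_-$ be the space of holomorphic functions on $|z|>R-\delta$ that vanish at infinity. These spaces, and $\mathcal O(\mathcal C_0)$, carry the topology of locally uniform convergence.

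**Lemma 11 (core).** *Let $R$ be large and good.*

*(i) If $\mathcal E$ is a finite divisor on $U$ with $\mathcal S\subset\mathcal O_X(\mathcal E)$ on $U$, then this inclusion has total codimension $\deg\mathcal E-g$.*

*(ii) There is a continuous linear map $T:\mathcal O(\mathcal C_0)\to H_-$ such that $f$ extends to a section over $U$ if and only if $\Pi_0f=Tf$.*

*Proof.* (i) The function $\eta/dz$ has winding number zero on $|z|=R$. Compare $\eta$ with a meromorphic differential on $\hat X$, which has degree $2g-2$. Since $dz$ has a double pole at infinity, the argument principle gives $\deg(\eta)|_U=2g$.

Taking annihilators and applying $\#$ reverses inclusions and preserves codimensions. By (D1) this operation fixes $\mathcal S$. It sends $\mathcal O_X(\mathcal E)$ to $\mathcal O_X(\tau((\eta)-\mathcal E))$. So the two inclusions
$$\mathcal O_X\big(\tau((\eta)-\mathcal E)\big)\subset\mathcal S\subset\mathcal O_X(\mathcal E)$$
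have equal codimension. The two codimensions add up to $2\deg\mathcal E-2g$.

(ii) Let $P_+=1-\Pi_0$, and consider $P_+:H^0(U,\mathcal O_X(\mathcal E))\to H_+$. By Mayer–Vietoris, its kernel and cokernel are $H^0$ and $H^1$ of $\mathcal O(\mathcal E-\infty)$ on $\hat X$. By Riemann–Roch its index is $\deg\mathcal E-g$.

Finite jets can be prescribed freely on the open surface $U$. So by (i), the closed subspace $W$ of sections of $\mathcal S$ has codimension $\deg\mathcal E-g$. Hence $P_+:W\to H_+$ has index zero.

Its kernel consists of functions with only negative Laurent coefficients. Choose a linear map $Q$, depending on finitely many negative Laurent coefficients, that takes this kernel isomorphically onto a complement of $P_+W$ in $H_+$ and has that complement as its range. Then $P_++Q:W\to H_+$ is bijective. Its inverse $J$ is continuous by the open mapping theorem.

Put $T=\Pi_0J(P_++Q)$. If $f\in W$, then $Tf=\Pi_0f$. Conversely, suppose $Tf=\Pi_0f$, and let $h=f-J(P_++Q)f$. Then $\Pi_0h=0$, so $Qh=0$. Also $(P_++Q)h=0$. Hence $h=0$ and $f\in W$. ∎

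### 4.2. The Baker–Akhiezer function

Let $E$ be the Banach space of bounded holomorphic functions on $\Omega$. For $x\in[0,2]$ define operators on $E$ by
$$K_0(x)\phi=\Pi_0\big[e^{-ixz}\,T(e^{ixz}\phi)\big],$$
$$K_a(x)\phi=\Pi_a\Big[b_a(z)\big(\phi(z)-e^{ix(\omega_a-1)z}\phi(\omega_az)\big)\Big].$$
The operator $K_0$ is smooth in $x$, and it is compact by Montel's theorem. The exponential in $K_a$ is uniformly bounded on $\mathcal C_a$, because
$$e^{ix(\omega_a-1)z}=e^{-2\pi im_ax}\,e^{ix(\omega_a-1)(z-a)}.\tag{17}$$
By (15),
$$|\partial_x^jK_a(x)\phi(z)|\le C_j\,\epsilon_a|a|^j\,\frac{\|\phi\|}{|z-a|}.\tag{18}$$

The sum $\sum_a|z-a|^{-2}$ is bounded on $\Omega$, independently of $R$. By Cauchy–Schwarz and (14), the series
$$K=K_0+\sum_{|a|>R}K_a$$
converges in operator norm together with $\sigma$ derivatives in $x$. Every function $K\phi$ tends to zero at infinity. Fix $R$ so large that $\|K-K_0\|\le1/2$ on $[0,2]$. Then $I-K(x)$ is Fredholm of index zero.

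**Proposition 12.** *For each $x\in[0,2]$ there is exactly one global section $\psi(x,\cdot)$ of $\mathcal S$ such that $\phi=e^{-ixz}\psi$ belongs to $E$ and tends to $1$ at infinity. It is given by $\phi=(I-K(x))^{-1}1$, and $\phi\in C^\sigma([0,2],E)$.*

*Proof.* Let $\phi\in E$. Multiplication by $e^{\pm ixz}$ preserves holomorphy in a disc. So by Lemmas 10 and 11, $e^{ixz}\phi$ extends to a global section if and only if $\Pi_0\phi=K_0\phi$ and $\Pi_a\phi=K_a\phi$ for all $|a|>R$.

These conditions say that $\phi-K\phi$ extends to a bounded entire function. So they hold exactly when $\phi-K\phi$ is constant, and the constant is then the limit of $\phi$ at infinity. It remains to prove that $I-K$ is injective.

Let $\phi=K\phi$ and $\psi=e^{ixz}\phi$. Using (18), (14) and $|z|\le|z-a|+|a|$, we get
$$|z\phi(z)|\le C+C\sum_a\epsilon_a\Big(1+\frac{|a|}{|z-a|}\Big)\le C'.$$
Integrate $\psi\psi^\#\eta$ over the boundary of $X_+\cap\{|\lambda|<r^n\}$, with $r$ good. By (D1), the residues above each point of $\Gamma$ sum to zero. By (D2), there are no poles on $X_0$.

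The part of the boundary outside $X_0$ is the upper half of the circle $|z|=r$. There
$$\psi\psi^\#=\phi(z)\overline{\phi(\bar z)}=O(r^{-2}).$$
Therefore
$$\int_{X_0\cap\{|\lambda|<r^n\}}|\psi|^2\eta=O(1/r).$$
The integrand is nonnegative and $\eta\not\equiv0$. Letting $r\to\infty$ shows that $\psi=0$ on $X_0$, hence on $X$. ∎

### 4.3. The differential equation

For large good $r$, put
$$K^r=K_0+\sum_{R<|a|<r}K_a,\qquad\phi^r=(I-K^r)^{-1}1,\qquad\psi^r=e^{ixz}\phi^r.$$
Then $\phi^r$ is smooth in $x$, and $\phi^r\to\phi$ in $C^\sigma([0,2],E)$.

Let $\Omega^r$ be $\Omega$ with the discs around all $|a|>r$ filled in. The function $\phi^r=1+K^r\phi^r$ is holomorphic on $\Omega^r\cup\{\infty\}$. Write its expansion at infinity as
$$\phi^r=1+\sum_{l\ge1}\xi_l^r(x)z^{-l}.$$
Choose $u_{n-2}^r,\dots,u_0^r$ successively so that the coefficients of $z^{n-2},\dots,z^0$ vanish in
$$\chi=\Big[(D+z)^n-z^n+\sum_{j\le n-2}u_j^r(D+z)^j\Big]\phi^r.$$
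Then $\chi\in E$ and $\chi(\infty)=0$.

Consider the holomorphic functions on $\Omega^r$ that extend to sections over the core and over the handles with $|a|<r$. They form a space that is stable under multiplication by $\lambda=z^n$. By Lemmas 10 and 11, this space is closed under locally uniform limits.

It therefore contains all $x$-derivatives of $\psi^r$, and hence $e^{ixz}\chi$. As in Proposition 12 we get $\chi=K^r\chi$, so $\chi=0$. Thus
$$\Big(D^n+\sum_ju_j^rD^j\Big)\psi^r=z^n\psi^r.\tag{19}$$

**Lemma 13.** *The functions $u_j^r$ are bounded in $H^{s+j}(0,2)$, uniformly in $r$.*

*Proof.* We first show that $\xi_l^r$ is bounded in $H^{\sigma+1-l}$ for $1\le l\le n-1$.

The contribution of $K_0\phi^r$ is bounded in $C^\sigma$. The coefficient of $z^{-l}$ in $\Pi_af$ is $\frac1{2\pi i}\oint_{|z-a|=3\delta}z^{l-1}f\,dz$. So by (17) the handles contribute
$$\sum_{R<|a|<r}\epsilon_a|a|^{l-1}\big(\Phi_a(x)+e^{-2\pi im_ax}\Psi_a(x)\big),$$
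where $\Phi_a,\Psi_a$ are bounded in $C^\sigma[0,2]$ uniformly in $a$ and $r$.

Differentiate at most $\sigma+1-l$ times. By (14), all resulting series are uniformly absolutely convergent, except the one in which $\sigma+1-l$ derivatives fall on the exponential. That series is $\sum c_ae^{-2\pi im_ax}\Psi_a$, with $(c_a)$ bounded in $\ell^2$.

Extend $\Psi_a$ to an even $4$-periodic function and expand it in a Fourier series. Each value of $m_a$ occurs at most $n-1$ times. Parseval's identity and Cauchy–Schwarz give
$$\Big\|\sum_ac_ae^{-2\pi im_ax}\Psi_a\Big\|_{L^2}\le C\sum_{d\in\mathbb Z}\Big(\sum_a|c_a\hat\Psi_a(d)|^2\Big)^{1/2}\le C\Big(\sum_a|c_a|^2\|\Psi_a\|_{H^1}^2\Big)^{1/2}\le C.$$
This proves the bound on $\xi_l^r$.

Now give $D^i\xi_l^r$ the weight $i+l$. By its recursive definition, $u_j^r$ is a universal polynomial of weight $n-j$ in these quantities, with $l\le n-1$. A factor of weight $e$ is bounded in $H^{s+n-e}$. So the linear terms are bounded in $H^{s+j}$. In a nonlinear term, every factor is bounded in the algebra $H^{s+j+1}$. ∎

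Along a subsequence, $u_j^r\rightharpoonup u_j$ weakly in $H^{s+j}(0,2)$. For $z\in\Omega$ we have $\psi^r\to\psi$ in $C^{n-1}[0,2]$. So (19) gives
$$L\psi=z^n\psi,\qquad L=D^n+\sum_ju_jD^j.$$

### 4.4. Properties of $L$

**Periodicity and the Floquet determinant.** For $x\in[0,1]$, the section $\mu^{-1}\psi(x+1,\cdot)$ satisfies the conditions that determine $\psi(x,\cdot)$, because $e^{iz}/\mu\to1$ in $\Omega$. Hence
$$\psi(x+1)=\mu\,\psi(x).$$
Also
$$D^j\psi=z^je^{ixz}(1+o(1)),\qquad 0\le j<n.\tag{20}$$
So for $z$ on a large good circle, the functions $\psi(\cdot,\omega z)$ form a fundamental system.

A monic equation is determined by a fundamental system. Therefore $u_j(x+1)=u_j(x)$, and $u_j\in H^{s+j}(\mathbb T)$. The multipliers of this fundamental system are the roots of $F(z^n,\cdot)$. So $F_L=F$ on the circle, and hence everywhere.

**Self-adjointness.** For $j<n$, the function $D^j\psi(x,\cdot)$ is a global section, since the conditions of Lemmas 10 and 11 are closed. By (D1), the trace
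$$\operatorname{Tr}\big(D^j\psi\cdot\psi^\#\,\eta/d\lambda\big)$$
is an entire function of $\lambda$. By (20) it equals $\delta_{j,n-1}+o(1)$ on good circles. So it equals $\delta_{j,n-1}$ identically.

Thus the $n$ values of $\psi^\#\eta/d\lambda$ over $\lambda$ form the last column of the inverse of the Wronskian matrix. The entries of that column solve the transposed equation
$$(-D)^ny+\sum_j(-D)^j(u_jy)=\lambda y.$$
Taking complex conjugates gives $L^*\psi=\lambda\psi$. So $L$ and $L^*$ share a fundamental system, and $L=L^*$. Hence $L\in\mathcal L_n^s$.

**The divisor.** The constant $1$ is a section, so $\psi(0,\cdot)=1$ by uniqueness. Thus $\psi=\psi_L$, and $\mathcal S_L\subset\mathcal S$. Both divisors are admissible. Lemma 11(i), applied for all large good $R$, gives $\mathcal S_L=\mathcal S$. So the map in Theorem 3 is surjective.

**Injectivity.** Let $L$ be any operator with data $(F,\mathcal S)$. By (12), $\psi_L$ is the function of Proposition 12, and this function determines $L$.

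**Reality.** If $L$ is real, then $\overline{\psi_L(x,\iota P)}=\psi_L(x,P)$. So $\mathcal S_L$ is invariant under complex conjugation $f\mapsto\overline{f\circ\iota}$. Conversely, if $F$ is real and $\mathcal S$ is invariant, the same identity follows from uniqueness in Proposition 12. Then $L$ and its complex conjugate share a fundamental system, so $L$ is real.

Together with §3, this proves Theorem 3. ∎

## 5. Proof of Theorem 1 and Corollary 2

Necessity in Theorem 1 was proved in §3. By Theorem 3, sufficiency follows from the next statement.

**Proposition 14.** *If $F$ satisfies (A), (R), (G), then an admissible divisor exists. If $n$ is even and (S) holds, it can be chosen invariant under $\iota$.*

*Proof.* Take $\eta=dk$. By Lemma 6, its zero divisor is $\tau$-invariant and avoids $X_0$. It also avoids $\Omega$.

If $\gamma_a=0$, then $dk/dz$ is $1+o(1)$ on one branch of $\Gamma_a$ and $\omega_a+o(1)$ on the other. So $dk$ has no zeros there.

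Suppose $\gamma_a\ne0$, and put $c=(\alpha_a+\beta_a)/2$. On $\Gamma_a$,
$$dk=\big[(h_a'+g_a'w)w+g_a(z)(z-c)\big]\frac{dz}w,$$
and $dz/w$ has no zeros or poles. The product of the bracket over the two sheets is $-\omega_a(z-a)^2+o(1)$. So $dk$ has exactly two zeros on $\Gamma_a$.

At such a zero, $z-c=-\varkappa w$ with $\varkappa=\frac{1+\omega_a}{1-\omega_a}+o(1)$. Therefore
$$(\varkappa^2-1)w^2=\frac{(\alpha_a-\beta_a)^2}4,\qquad\varkappa^2-1=\frac{4\omega_a}{(1-\omega_a)^2}+o(1).$$
So both zeros satisfy
$$|z-\alpha_a|\le C|\alpha_a-\beta_a|.\tag{21}$$

We now split the zero divisor as $(dk)=\mathcal D+\tau\mathcal D$.

- In the core, and in the handles with $a$ real, let $\mathcal D$ consist of the zeros in $X_+$.
- For each pair of smooth handles $\Gamma_a\ne\Gamma_{\bar a}$, let $P_1,P_2$ be the zeros in $\Gamma_a$. Put $P_1$ and $\tau P_2$ in $\mathcal D$.

Every smooth handle then contains exactly one point of $\mathcal D$.

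Let $\mathcal S$ consist of all germs on $X$ with poles bounded by $\mathcal D$. Condition (D1) holds because $(dk)=\mathcal D+\tau\mathcal D$. Condition (D2) holds because $\mathcal D$ avoids $X_0$. On a nodal handle, (5) shows that $\mathcal S=\mathcal O(\zeta_a)$ with $\zeta_a$ the node. Now (D3) follows from (21) and (G).

Finally, assume (S). For large $a$, the points $\alpha_a,\beta_a$ lie on $\mathbb Ra$, and $d_a\le0$ between them. If they are distinct, then by (4) the closed curve in $\Gamma_a$ over $[\alpha_a,\beta_a]$ is fixed pointwise by $\iota$.

On this curve $\operatorname{Re}k$ is constant. So the points where $\operatorname{Im}k$ is largest and smallest are the two zeros of $dk$. Both are therefore fixed by $\iota$. Since $\iota$ also preserves $X_+$ and the core, $\mathcal D$ is $\iota$-invariant. ∎

*Proof of Corollary 2.* The real operators in $\mathcal L_4^s$ are exactly the operators $H$ of the corollary. Put
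$$F=(\mu^2-2T_1\mu+1)^2-4\rho\mu^2.$$
We use the equivalence
$$\tfrac12(\mu+\mu^{-1})=\cos z+o(e^{|\operatorname{Im}z|})\iff\{\mu,\mu^{-1}\}=\{e^{\pm iz}(1+o(1))\}.$$
For the forward direction, assume $\operatorname{Im}z\le0$ and put $\mu=e^{iz}t$. Then $t^2-(1+e^{-2iz}+o(1))t+e^{-2iz}=0$, and this equation has a root $t=1+o(1)$. The converse is immediate. Applying the equivalence to $z$ and to $iz$ shows that condition 1 is (A).

Condition 2 is (R).

The set $\mathcal A$ consists of the points $\pi m$ and $\pi m(1\pm i)$. Near $\pi m$, the function $d_a$ is a nonvanishing multiple of $(T_1-(-1)^m)^2-\rho$. Near $\pi m(1\pm i)$, it is a nonvanishing multiple of $\rho$. So condition 4 is (G).

The discriminant of $F$ vanishes exactly where $\rho=0$ or some $\Delta_j=\pm1$. So, given condition 2, condition 3 is (S). ∎

**Example.** Singular curves cannot be ignored, even for $H=\partial^4$. In this case $X$ is the $z$-plane. Let $a=\pi(1+i)$ and
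$$\eta=\frac{z^2(z^2+2\pi^2)}{z^4+4\pi^4}\,dz.$$
The residues of $\eta$ are $\pi/2$ at $a,\bar a$ and $-\pi/2$ at $a',\bar a'$.

Let $\mathcal S$ allow simple poles at $0$ and $i\sqrt2\pi$ and no others, and impose $f(a)=f(a')$ and $f(\bar a)=f(\bar a')$. This divisor is admissible for every $s$. It is $\iota$-invariant and differs from the divisor of $\partial^4$.

By Theorem 3, there is a smooth real pair $(p,q)\ne(0,0)$ with the same Lyapunov function as $\partial^4$. So the analogue of Borg's theorem fails at order four, even when the entire band structure is given.

## 6. Proof of Theorem 4

We adapt the idea of modified Fourier coefficients from [DM, Pö]. In the notation of §3.2, put
$$\kappa_a(L)=N_{-m,0}(z^*,k^*),\qquad v_a(L)=V_{-m,0}(a)=\sum_j\hat u_j(-m)a^j.$$
For $L$ in a bounded set and large $a$, the number $\kappa_a$ depends continuously on $L$. By (6),
$$|\kappa_a-v_a|\le C|m|^{-s-1}\log|m|.\tag{22}$$

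For fixed $m$, the $n-1$ numbers $a/m$ with $m_a=m$ are distinct and independent of $m$. So the $v_a$ are obtained from the numbers $m^j\hat u_j(-m)$ by a fixed invertible Vandermonde matrix.

Self-adjointness means $\overline{V_{ll'}(k)}=V_{l'l}(\bar k)$. These are polynomial identities of degree at most $n-2$, so self-adjointness is equivalent to $\bar v_a=v_{-a}$ for all $a$. In the same way, reality is equivalent to $\bar v_a=v_{a'}$.

The $\kappa_a$ have the same symmetries. Shifting indices in (8) gives $\kappa_{a'}=N_{0,-m}(z^*,k^*)$. Conjugating (8) then gives $\bar\kappa_a=\kappa_{-a}$. For real $L$, (11) gives $\bar\kappa_a=\kappa_{a'}$.

Fix $L^0\in\mathcal L_n^s$ and a large integer $m_0$. Let $\mathcal Z$ be the set of $L\in\mathcal L_n^s$ such that

- $L$ has the same Fourier coefficients as $L^0$ for $|m|\le m_0$;
- $|v_a(L)|\le|m_a|^{-s-2/3}$ for $|m_a|>m_0$;
- $L$ is real if $L^0$ is.

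The set $\mathcal Z$ is nonempty, compact and convex. It lies in an arbitrarily small neighbourhood of $L^0$ when $m_0$ is large.

Define a map on $\mathcal Z$ by replacing $v_a$ with $v_a-\kappa_a$ for $|m_a|>m_0$. By (22) and the symmetries, for large $m_0$ this map sends $\mathcal Z$ continuously into itself. Schauder's theorem gives a fixed point $L$.

For this $L$ we have $N(z^*,k^*)=0$ whenever $|m_a|>m_0$. So $\det N$ vanishes to second order at $(z^*,k^*)$. By the Weierstrass preparation theorem, $\det N$ is a nonvanishing multiple of $(k-h_a)^2-d_a/4$. Hence $d_a$ has a double zero, and $\gamma_a=0$. ∎
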